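# Almost all Markov numbers are unique: a polylogarithmic bound for ties in the Markov ordering

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lagisquet, Pelantová, Tavenas and Vuillon proved that the generalized Markov numbers $m_{p,q}$ are strictly ordered along lines in three directions, and conjectured that they are all distinct. We show that in the range $0\le p\le q\le N$ they are strictly ordered in all but $(\log N)^{O(1)}$ directions. In fact there are only $(\log N)^{O(1)}$ coincidences, apart from multiples of coincidences between coprime pairs. In particular, Frobenius's uniqueness conjecture fails for at most $(\log\log x)^{O(1)}$ of the $\asymp(\log x)^2$ Markov numbers up to $x$.

## 1. Introduction

A Markov triple is a solution of $x^2+y^2+z^2=3xyz$ in positive integers. Up to order, the triples are labelled by the reduced fractions $p/q\in[0,1]$, and the Markov number $m_{p/q}$ is the largest entry. Frobenius's conjecture says that these numbers are distinct.

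Lagisquet, Pelantová, Tavenas and Vuillon [LPTV] defined $m_{p,q}$ for all pairs, coprime or not, and conjectured that these numbers are still distinct for $p\le q$. Their main theorem says that, for $p<q$,
$$m_{p,q}<m_{p,q+1},\qquad m_{p,q}<m_{p+1,q},\qquad m_{p+1,q}<m_{p,q+1}.$$
So no value is repeated on a line of slope $0$, $\infty$ or $-1$ in the $(q,p)$-plane.

### Previous results

*Ordering.* Lee, Li, Rabideau and Schiffler [LLRS] proved monotonicity along lines of slope at least $-8/7$ or at most $-5/4$. Gaster [Ga], for coprime pairs, and Huang [Hu], for all pairs, found the sharp range. Monotonicity holds for slopes outside an interval with endpoints approximately $-1.2417$ and $-1.1432$. For rational slopes inside it, there are lines on which the values first fall and then rise. See [BH, OS] for related equations. The monotonicity statement therefore cannot be extended to more slopes, and it leaves open whether values repeat on the remaining lines.

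*Uniqueness.* Frobenius's conjecture is known for special families such as prime powers (see [Ai]), and has been checked up to $10^{500000}$ [TZ]. The best general multiplicity bound is due to Doan, Li and Nguyen [DLN]: a Markov number $m$ has $O((\log\log 3m)^2)$ labels. Zagier [Za] showed that the number of triples with largest entry at most $x$ is asymptotic to $c_Z(\log x)^2$, where $c_Z=0.1807\ldots$. Together these give $\gg(\log x/\log\log x)^2$ distinct Markov numbers up to $x$. To my knowledge, it was not known that a positive proportion of Markov numbers are unique.

### New results

Put
$$\mathcal S=\{(q,p)\in\mathbb Z^2: q\ge1,\ 0\le p\le q\},\qquad m(q,p)=m_{p,q}.$$
Let $|\cdot|$ be the maximum norm, let $\mathcal S_N=\{u\in\mathcal S:|u|\le N\}$, and let $\mathcal P$ be the set of primitive vectors in $\mathcal S$.

A **tie** is a pair $(u,v)\in\mathcal S^2$ with $u\ne v$ and $m(u)=m(v)$. If $\alpha,\alpha'\in\mathcal P$ form a tie, then so do $g\alpha,g\alpha'$ for every $g\ge2$, by (2) below. We call these multiples *derived*. All other ties, including all ties between primitive vectors, are **essential**.

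**Theorem 1.** *There is an absolute constant $C$ such that, for $N\ge3$, the number of essential ties in $\mathcal S_N$ is $O((\log N)^C)$.*

**Corollary 2.**

1. *For all but $O((\log N)^C)$ slopes, the values of $m$ are pairwise distinct on the intersection of $\mathcal S_N$ with every line of that slope.*
2. *At most $O((\log\log x)^C)$ Markov numbers up to $x$ are the largest entry of more than one triple. The number of distinct Markov numbers up to $x$ differs from the number of triples by $O((\log\log x)^C)$, and so is asymptotic to $c_Z(\log x)^2$.*
3. *The total number of unordered ties in $\mathcal S_N$ is $\kappa N+O((\log N)^C)$. Here $\kappa\ge0$ is a constant that vanishes if and only if Frobenius's conjecture is true.*

The monotonicity theorems leave $\asymp N^2$ slopes undecided in part 1.

*Proof of the corollary.* A derived tie determines the same slope as the essential tie it comes from, which gives part 1. Part 2 follows because $m(\alpha)\le x$ implies $|\alpha|\ll\log x$, by (4) below. For part 3, a primitive tie with $s=\max(|\alpha|,|\alpha'|)$ has $\lfloor N/s\rfloor$ multiples in $\mathcal S_N$, counting itself. Take $\kappa=\sum 1/s$ over unordered primitive ties. By Theorem 1 and dyadic summation, the terms with $s>N$ sum to $O((\log N)^C/N)$. ∎

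We do not prove Frobenius's conjecture, and we do not compute $C$.

### Method

The function $\log 3m$ is close to the convex norm of McShane and Rivin [MR]. That norm has an exponentially small corner at each rational direction; the corner weights appear in [Ga, Hi, DLN]. As in [DLN], we cut at rational directions of small height to obtain cones on which the norm is nearly linear.

We then follow the ties through a tree of products of such cones. An argument in real quadratic fields shows that this tree branches slowly (Section 4). Many ties would therefore form widely separated clusters (Section 5). Such clusters force linear relations on the gradient of the norm that are incompatible with its corners (Section 6). Apart from standard facts about Markov numbers, the only outside input is a lower bound for linear forms in logarithms.

## 2. Preliminaries

Write $(q,p)\wedge(q',p')=qp'-pq'$. We compare vectors of $\mathcal S$ by slope, so $u<v$ means $u\wedge v>0$.

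A *Farey pair* consists of $\alpha,\beta\in\mathcal P$ with $|\alpha\wedge\beta|=1$. Its *cone* is the set of points of $\mathcal S$ strictly between them. Its *mediant* is $\alpha+\beta$, whose *parents* are $\alpha$ and $\beta$. Every Farey pair arises from $(1,0),(1,1)$ by repeatedly replacing one member by the mediant. Starting from any Farey pair, this process reaches every primitive vector of its cone.

We use the following facts about the Markov tree [Ai]. For a Farey pair, $(m(\alpha),m(\beta),m(\alpha+\beta))$ is a Markov triple with distinct, pairwise coprime entries, of which the last is the largest. Different unordered pairs give different triples. With $t_\alpha=3m(\alpha)$, solving the Markov equation gives
$$t_{\alpha+\beta}=\tfrac12\Big(t_\alpha t_\beta+\sqrt{(t_\alpha^2-4)(t_\beta^2-4)-16}\Big).\tag{1}$$
In particular:

**(U)** An ordered Farey pair $(\alpha,\beta)$ is determined by $(t_\alpha,t_\beta)$.

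For $\alpha\in\mathcal P$ and $g\ge1$, define $f>0$, $c_\alpha$ and $h$ by
$$2\cosh f(\alpha)=t_\alpha,\qquad f(g\alpha)=gf(\alpha),\qquad c_\alpha=\log\coth f(\alpha),\qquad h=\log 3m.$$
Then $c_\alpha\ge 2e^{-2f(\alpha)}$ and $c_\alpha=2e^{-2f(\alpha)}(1+O(e^{-4f(\alpha)}))$.

By [LPTV], $m(g\alpha)$ is the upper right entry of the $g$-th power of a Cohn matrix. This matrix has determinant $1$, trace $t_\alpha$ and upper right entry $m(\alpha)$. The Cayley–Hamilton theorem gives
$$m(g\alpha)=m(\alpha)\frac{\sinh gf(\alpha)}{\sinh f(\alpha)},\qquad h(g\alpha)=gf(\alpha)+c_\alpha+\log\big(1-e^{-2gf(\alpha)}\big).\tag{2}$$
So $m(g\alpha)$ is strictly increasing in $g$ and in $f(\alpha)$, and $0<h(g\alpha)-f(g\alpha)<c_\alpha<1$.

Deleting the $16$ in (1) gives $2\cosh(f(\alpha)+f(\beta))$, and changes the right side by $O(1/(t_\alpha t_\beta))$. Hence, for a Farey pair,
$$0<\Delta(\alpha,\beta):=f(\alpha)+f(\beta)-f(\alpha+\beta)\ll e^{-2f(\alpha+\beta)}.\tag{3}$$
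Induction using (3) and $t_{\alpha+\beta}\ge t_\alpha t_\beta/2$ gives the first estimate below, and the second follows from it:
$$|u|\ll f(u)\le2|u|,\qquad \sum_{\gamma\in\mathcal P,\ f(\gamma)\ge T}|\gamma|e^{-2f(\gamma)}\ll T^3e^{-2T}\quad(T\ge1).\tag{4}$$

### Fans

For $\alpha\in\mathcal P$ put
$$t=t_\alpha,\quad D=t^2-4,\quad K=\mathbb Q(\sqrt D),\quad \varepsilon=e^{f(\alpha)}=\frac{t+\sqrt D}2,\quad \mu=\frac4D,\quad \nu=1+\mu=\frac{t^2}D.$$
Then $K$ is a real quadratic field, $\varepsilon$ is a unit of norm $1$, and $\log\nu=2c_\alpha$. A bar denotes conjugation in $K$.

For a Farey pair $\alpha,\beta$ and $k\ge0$, put
$$\beta_k=\beta+k\alpha,\qquad y_k=(t_{\beta_{k+1}}-t_{\beta_k}/\varepsilon)/\sqrt D.$$
The Markov equation and the recurrence $t_{\beta_{k+2}}=t\,t_{\beta_{k+1}}-t_{\beta_k}$ give
$$y_{k+1}=\varepsilon y_k,\qquad y_k+\bar y_k=t_{\beta_k},\qquad y_k\bar y_k=\nu.\tag{5}$$
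Also $\sqrt D\,y_k$ is an algebraic integer. Since $t_{\beta_{k+1}}\ge t\,t_{\beta_k}/2$, we have $t_{\beta_k}/3\le y_k\le t_{\beta_k}$. From $\operatorname{arcosh}(x/2)=\log x-x^{-2}+O(x^{-4})$ we obtain
$$f(\beta_k)=\log y_k+\mu y_k^{-2}+O(y_k^{-4}).\tag{6}$$

The next lemma is a form of the known corner formulas [Ga, Hi, DLN]. We include a proof.

**Lemma 3.** *There are linear forms $\lambda_u$ on $\mathbb R^2$, for $u\in\mathcal S$, with $\lambda_u(u)=f(u)$, $\|\lambda_u\|\asymp1$, and*
$$(\lambda_v-\lambda_u)(w)=2\sum_{\gamma\in\mathcal P,\ u\le\gamma<v}c_\gamma\,\gamma\wedge w\qquad(u\le v).\tag{7}$$

*Proof.* For $T\ge2$ let $\mathcal P_T=\{\gamma\in\mathcal P:f(\gamma)\le T\}$. This set is closed under taking parents, so consecutive elements form Farey pairs. Interpolate $f$ linearly on their cones. The result is a linear form plus $\sum J_\gamma(T)\max(\gamma\wedge u,0)$, summed over the $\gamma\in\mathcal P_T$ other than $(1,0)$ and $(1,1)$.

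If $\gamma$ has parents $\gamma_\pm$, its neighbours in $\mathcal P_T$ have the form $\gamma_++k\gamma$ and $\gamma_-+l\gamma$, and
$$J_\gamma(T)=f(\gamma_++k\gamma)+f(\gamma_-+l\gamma)-(k+l+1)f(\gamma).$$
The two fans around $\gamma$ start at $y_0^\pm=(\varepsilon t_{\gamma_\pm}-t_{\gamma_\mp})/\sqrt D$, and the Markov equation gives $y_0^+y_0^-=\varepsilon\nu$. By (6), the displayed expression tends to $\log\nu=2c_\gamma$ as $k,l\to\infty$. Each increase of $k$ or $l$ subtracts one of the defects (3), whose mediant has $f>T$. Hence
$$\sum_\gamma|\gamma|\,|J_\gamma(T)-2c_\gamma|\ll T^3e^{-2T}.$$
Letting $T\to\infty$, we get $f(u)=\lambda_*(u)+2\sum_{\gamma<u}c_\gamma\,\gamma\wedge u$ for some linear form $\lambda_*$. (The term $\gamma=(1,0)$ is linear on $\mathcal S$, so it may be included.) Put $\lambda_u(w)=\lambda_*(w)+2\sum_{\gamma<u}c_\gamma\,\gamma\wedge w$. The bounds on $\|\lambda_u\|$ follow from (4). ∎

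Taking $w=(0,1)$ in (7), all terms are positive. Thus
$$\|\lambda_v-\lambda_u\|\ge e^{-2f(\gamma)}\qquad\text{if }\gamma\in\mathcal P\text{ and } u<\gamma<v.\tag{8}$$

**Lemma 4.** *Suppose $M\in GL_2(\mathbb Z)$ maps a Farey pair to a Farey pair. If $t_{M\alpha}=t_\alpha$ for two different primitive vectors $\alpha$ in the cone of the first pair, then $M$ is the identity.*

*Proof.* Suppose not, and put $s(\alpha)=t_{M\alpha}-t_\alpha$. Consider Farey pairs in the closed cone. By (U), $s$ does not vanish at both ends of such a pair. The right side of (1) is strictly increasing in each variable. So if $s\ge0$ at both ends, or $s\le0$ at both ends, then $s$ has no zero strictly between them.

A pair whose cone contains two zeros therefore has strictly opposite signs at its ends. Its mediant is not a zero, since otherwise it would be the only one. One of the two halves is then free of zeros, and the other contains both. This can be repeated forever, which is absurd, since one of the two zeros must eventually be a mediant. ∎

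**Lemma 5.** *Let $S$ be large, and take a Farey pair whose members both have $f>S$. Let $I$ be the set of primitive vectors in a nondegenerate interval of slopes that lies in the cone of the pair and avoids its mediant. Let $\alpha$ minimize $f$ on $I$, and let $\beta$ minimize $f$ on $I\setminus\{\alpha\}$. Then $|\alpha\wedge\beta|=1$, and*
$$f(\beta)\ge f(\alpha)+S-1,\qquad f(\gamma)\ge f(\beta)+S-1\quad\text{for }\gamma\in I\setminus\{\alpha,\beta\}.$$

*Proof.* All primitive vectors in the closed cone have $f>S$. Given a subinterval of the cone, subdivide towards it until a mediant $\gamma_0$ first falls in it. Every other primitive vector of the subinterval is the mediant of $\gamma_0$ and one of its parents, or a descendant of such a mediant. By (3), it has $f\ge f(\gamma_0)+S-1$.

Applied to $I$, this gives $\gamma_0=\alpha$ and the first inequality. Let $\alpha_\pm$ be the parents of $\alpha$. Applied to the parts of $I$ on either side of $\alpha$, when nonempty, it gives minimizers $\beta_\pm=\alpha_\pm+k_\pm\alpha$. It remains to show that $|f(\beta_+)-f(\beta_-)|\ge S-1$ when both exist.

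By (3) and (4), as $S\to\infty$,
$$f(\beta_\pm)=f(\alpha_\pm)+k_\pm f(\alpha)+o(1),\qquad f(\alpha)=f(\alpha_+)+f(\alpha_-)+o(1).$$
If $k_+\ne k_-$, the difference is at least $2S-o(1)$. If $k_+=k_-$, it is $f(\delta)+o(1)$, where $\delta=\pm(\alpha_+-\alpha_-)$. This vector lies in the closed cone because $\alpha$ is not the mediant of the original pair. So $f(\delta)>S$. ∎

## 3. Cells and boxes

From now on $N$ is large, $\Lambda=\log N$, and "tie" means an essential tie in $\mathcal S_N$. An integer, integer vector or rational number is **tame** if its height is $N^{O(1)}$. We write $O^*(x)$ for $O(N^{O(1)}x)$. These exponents are always absolute.

The theorem of Baker and Wüstholz [BW] implies the following. Let $x_1,\dots,x_r$ be positive real algebraic numbers in a field of degree at most $d$, with logarithmic heights at most $A$, where $A\ge1$. Let $b_i$ be integers with $|b_i|\le B$, where $B\ge3$. Then $\sum b_i\log x_i$ is either zero or at least $\exp(-O_{r,d}(A^r\log B))$ in absolute value. We use only this consequence:

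**(B)** Consider a combination, with tame integer coefficients, of the logarithms of at most four positive algebraic numbers of bounded degree and logarithmic height $O(\Lambda)$. If it is $O^*(e^{-\Lambda^6})$, then it is zero.

The *levels* are the numbers $T_j=1.1^j\Lambda^6$, $j\ge0$. For a level $T$, put $T^+=1.1T$. We partition $\mathcal S$ into $O(T^2)$ **$T$-cells** of three kinds:

- *points* $\{u\}$ with $f(u)\le T$;
- *tails* $\{g\alpha:gf(\alpha)>T\}$ with $\alpha\in\mathcal P_T$;
- *cones* of consecutive elements of $\mathcal P_T$.

These partitions become finer as $T$ grows. For $T\ge2N$, every cell meeting $\mathcal S_N$ is a point, so we only need levels $T=O(N)$. A **$T$-box** is a product of two $T$-cells.

If $u$ and a tame vector $w$ lie in the same $T$-cone, then (2), (4) and (7) give
$$\|\lambda_w-\lambda_u\|=O^*(e^{-2T}),\qquad f(w),\,h(w)=\lambda_u(w)+O^*(e^{-2T}).\tag{9}$$
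Together with (2), this shows that on every $T$-cell, within $\mathcal S_N$, the function $h$ is affine up to $O^*(e^{-2T})$.

## 4. Slow branching

**Proposition 6.** *The ties in a $T$-box lie in $O(\Lambda^4)$ boxes of level $T^+$.*

### 4.1. The first nonlinear term

Fix a $T$-cell that is not a point. We attach to it a vector $\alpha\in\mathcal P$, and hence $t,D,K,\varepsilon,\mu,\nu$, and an affine function $L$. Each $u$ in the cell gets an *index* $k$. Each *regular* $u$ also gets a number $X(u)\in K$.

**Tails.** Write $u=k\alpha$, and call $u$ regular if $f(u)\le T^+$. Put $L(u)=kf(\alpha)+c_\alpha$ and $X(u)=-\varepsilon^{-2k}$.

**Cones.** Name the ends $\alpha,\beta$ so that $f(\alpha)\le f(\beta)\le T<f(\alpha+\beta)$. Then $f(\beta)>T/2$. By (3), primitive vectors strictly between $\beta_k$ and $\beta_{k+1}$ have $f\ge1.5T-1$, and even $f\ge2T-1$ if $k\ge1$. So the elements of $\mathcal P_{T^+}$ in the cone are $\beta_1,\dots,\beta_{k^*}$, for some $k^*\ge0$.

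Each $u$ in the cone can be written uniquely as
$$u=a\beta_k+b\beta_{k+1},\qquad a\ge1,\ b\ge0,\ k\ge0.$$
Call $u$ regular if $1\le k<k^*$. By (5), there is a linear form $L$ with $L(\beta_k)=\log y_k$ for all $k$. Put
$$X(u)=\theta\,y_k^{-2},\qquad \theta=\begin{cases}\mu(a+b\varepsilon^{-2})&\text{if }b\ge1,\\ \mu+1&\text{if }b=0,\ a=1,\\ a\mu+2&\text{if }b=0,\ a\ge2.\end{cases}$$

For both kinds of cell, the irregular vectors make up at most four $T^+$-cells. The regular vectors of a given index make up at most three.

**Lemma 7.** *Let $u,\tilde u\in\mathcal S_N$ be regular vectors of the cell.*

*(a) We have $h(u)=L(u)+X(u)+O^*(e^{-4T})$ and $e^{-2T^+}\ll|X(u)|\ll Ne^{-2T}$.*

*(b) If the index of $\tilde u$ exceeds that of $u$ by at least $\Lambda^2$, then $|X(\tilde u)|\le(Nt)^{-\Lambda/3}|X(u)|$.*

*(c) The number $t^4X(u)$ is an algebraic integer, and $t^{-2}\le X\bar X\ll N^2$. In a cone, $X\bar X\ge1$ if $b=0$, and*
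$$X\bar X=16\,\frac{ab\,t^2+(a-b)^2}{t^4}\qquad\text{if }b\ge1.\tag{10}$$

*Proof.* For tails, (a) and (c) are immediate from (2). Consider a cone, and note that $a+b\le N$.

If $b\ge1$, then (2), (4) and (7) give $h(u)=af(\beta_k)+bf(\beta_{k+1})+O^*(e^{-4T})$, and we apply (6). If $b=0$, we apply (2) and (6) directly. The bounds on $X$ follow from $\varepsilon^{-2}\le\mu\le\theta\ll N$, $y_k\gg e^T$ and $y_{k+1}\ll e^{T^+}$. This proves (a).

By (5), $t^4X=(D\theta)(\sqrt D\,\bar y_k)^2$ is an algebraic integer, and $X\bar X=\theta\bar\theta/\nu^2$. This gives (c).

For either kind of cell, the ratio in (b) is $O(N\varepsilon^{2-2\Lambda^2})$. Now use $t\le\varepsilon^2\le t^2$ and $t^\Lambda\ge(Nt)^{1/2}$. ∎

### 4.2. Equal nonlinear terms are impossible

For a tie $(u,v)$ in a $T$-box, primes denote the data attached to $v$.

**Lemma 8.** *There is no tie $(u,v)$ with $u$ and $v$ regular, $K=K'$ and $X(u)=X'(v)$.*

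*Proof.* Suppose there is one. The number $X$ is negative for tails and positive for cones, so the two cells are of the same kind.

If both are tails, then $kf(\alpha)=k'f(\alpha')$. By (2), $c_\alpha=c_{\alpha'}$. Hence $m(\alpha)=m(\alpha')$ and $k=k'\ge2$, so the tie is derived. Derived ties have been excluded.

So both cells are cones. Write $y=y_k$ and $n=a+b$, so that $L(u)=n\log y+b\log\varepsilon$. Lemma 7(a) gives
$$L(u)-L'(v)=O^*(e^{-4T}).\tag{11}$$

*Step 1. Either $t$ and $t'$ are tame, or $t=t'>N$ and $b,b'$ are both zero or both positive.*

If $b=0$, then by (5)
$$\frac{(X+\bar X)^2}{X\bar X}=\Big(\frac{m(\beta_k)^2\,(9m(\alpha)^2-4)}{m(\alpha)^2}-2\Big)^2.\tag{12}$$
As $m(\beta_k)$ and $m(\alpha)$ are coprime, this rational number has denominator $m(\alpha)^4$ or $(m(\alpha)/2)^4$.

Suppose $b\ge1$ and $b'=0$. Then $X\bar X\ge1$, so $t\ll N$ by (10). By Lemma 7(c), $(X+\bar X)^2/(X\bar X)$ has a tame denominator. Applying (12) to $v$ shows that $t'$ is tame. The case $b=0$, $b'\ge1$ is symmetric.

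In the remaining cases, write $t=Gs$ and $t'=Gs'$ with $\gcd(s,s')=1$. We claim that $s$ and $s'$ are tame. If $b=b'=0$, then (12) gives $t/t'\in\{\frac12,1,2\}$. If $b,b'\ge1$, put $A=ab$ and $B=|a-b|$. Then (10) gives $1/N\le s/s'\le N$ and
$$(AG^2s^2+B^2)\,s'^4=(A'G^2s'^2+B'^2)\,s^4.$$
Hence $s\mid B$ and $s'\mid B'$. This proves the claim unless $B=B'=0$. In that case $s^2/s'^2=A/A'$, and the claim holds again.

Now $Ds'^2-D's^2=4(s^2-s'^2)$. Since $K=K'$, the integers $Ds'^2$ and $D's^2$ have the same squarefree part. If they differ, they differ by at least the sum of their square roots. So either $s=s'$, or $t$ and $t'$ are tame. This completes Step 1.

*Step 2. We have $t=t'$. Moreover $n=n'$, except possibly when $b=b'=0$.*

If $t=t'>N$ and $b,b'\ge1$, then (10) gives $ab=a'b'$ and $|a-b|=|a'-b'|$. So $n=n'$.

Suppose instead that $t$ and $t'$ are tame. Write $y=\eta\varepsilon^j$ with $1\le\eta<\varepsilon$ and $j=O(N)$. Since $\sqrt D\,\eta$ is integral and $\eta\bar\eta=\nu$, both $\eta$ and $\varepsilon$ have logarithmic height $O(\Lambda)$. The same holds for $v$. By (B) and (11), $y^n\varepsilon^b=y'^{\,n'}\varepsilon'^{\,b'}$. Taking norms gives $\nu^n=\nu'^{\,n'}$.

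In lowest terms, the numerator and denominator of $\nu$ differ by $1$ or $4$. So $\nu$ is not a perfect power in $\mathbb Q$, and neither is $\nu'$. Hence $\nu=\nu'$ and $n=n'$.

*Step 3. Put $\sigma=(a-b)/n\in(-1,1]$. Then $\sigma=\sigma'$.*

This is clear if $b=b'=0$, so we may assume $n=n'$. With $\ell=\log\varepsilon$ we have
$$\frac X{\bar X}=\frac\theta{\bar\theta}\,\nu^2y^{-4},\qquad \frac\theta{\bar\theta}=\frac{a+b\varepsilon^{-2}}{a+b\varepsilon^{2}}=\varepsilon^{-2}\,\frac{1+\sigma\tanh\ell}{1-\sigma\tanh\ell}.\tag{13}$$
Put $\psi(\sigma)=\sigma\ell-\operatorname{artanh}(\sigma\tanh\ell)$. Then
$$\log(X/\bar X)=2\log\nu-4L(u)/n-2\psi(\sigma).$$
By (11), $\psi(\sigma)-\psi(\sigma')=O^*(e^{-4T})$.

The function $\psi$ is odd, is strictly concave on $[0,1]$, and vanishes at $0$ and $1$. Its value at $1/2$ increases with $\ell$, so is bounded below by a positive absolute constant. Thus $|\psi(\sigma)|\gg1/N$ unless $\sigma\in\{0,1\}$.

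If $b,b'\ge1$, then (10) and $n=n'$ give $\sigma'=\pm\sigma$. The bound on $\psi$ then forces $\sigma'=\sigma$.

Suppose exactly one of $b,b'$ is zero, say $b'$. Then $\sigma'=1$ and $\sigma\ne1$, so the bound forces $\sigma=0$. By (13), $y'/y=\varepsilon^{1/2}$. This is an element of $K$ of norm $1$, so its trace $\varepsilon^{1/2}+\varepsilon^{-1/2}=\sqrt{t+2}$ is rational. That is impossible, because $t+2\equiv2\pmod3$.

*Conclusion.* By (13), $y=y'$. By (5) and (U), $(\alpha,\beta_k)=(\alpha',\beta'_{k'})$. Finally, $\theta=\theta'$ and $\sigma=\sigma'$ give $(a,b)=(a',b')$. So $u=v$, a contradiction. ∎

### 4.3. Proof of Proposition 6

Call two indices *far* if they differ by at least $\Lambda^2$. Any six ties $(u_i,v_i)\in\mathbb Z^4$ satisfy an *affine relation*
$$\sum r_i=0,\qquad\sum r_i(u_i,v_i)=0,$$
with tame integers $r_i$, at least two of which are nonzero.

*Selecting ties.* Suppose six ties in the box have their $v_i$ in one $T^+$-cell, and have regular $u_i$ with pairwise far indices. On that $T^+$-cell, $h$ is affine up to $O^*(e^{-2T^+})$. So an affine relation gives $\sum r_iX(u_i)=O^*(e^{-2T^+})$. But by Lemma 7(a,b), one term dominates this sum, and that term is $\gg N^{\Lambda/3}e^{-2T^+}$. This is a contradiction.

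So each $T^+$-cell on one side is paired by ties with only $O(\Lambda^2)$ cells on the other side. This settles the case where a factor of the box is a point. It also shows that the ties with an irregular member occupy $O(\Lambda^2)$ boxes. Likewise, the ties whose index on a given side is not far from a given index occupy $O(\Lambda^4)$ boxes.

Suppose the number of occupied boxes exceeds a large constant times $\Lambda^4$. We can then greedily choose $22$ ties that are regular and have pairwise far indices on both sides. Put $X_i=X(u_i)$ and $X_i'=X'(v_i)$. Every affine relation among six of them gives
$$\sum r_i(X_i-X_i')=O^*(e^{-4T}).\tag{14}$$

At most five of these ties have $|X_i|>2|X_i'|$. Otherwise one term of size $\gg e^{-2T^+}$ would dominate (14). By symmetry, at most five have $|X_i'|>2|X_i|$. So there are twelve for which $|X_i|$ and $|X_i'|$ agree within a factor $2$. Number them by decreasing $|X_i|$, and put $H=Ntt'$. Lemma 7(b) gives
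$$|X_{i+1}/X_i|\le H^{-\Lambda/7},\qquad |X'_{i+1}/X'_i|\le H^{-\Lambda/7}.\tag{15}$$
Comparing with Lemma 7(a) shows that $H=e^{o(T)}$.

Choose an affine relation among the first six ties and another among the last six. Put
$$R=\sum_{i\le6}r_iX_i,\qquad Q=\sum_{i\ge7}r_iX_i,$$
and define $R'$ and $Q'$ in the same way from the $X_i'$. By (15), these four numbers are nonzero and $|R|>|Q|$. By (15) and Lemma 7(c), $|\bar X_{i+1}/\bar X_i|\ge H^{\Lambda/7-O(1)}$, so $|\bar R|<|\bar Q|$. Therefore $R/Q$ is irrational.

*The fields coincide.* Suppose $K\ne K'$, and let $\Theta=RQ'-R'Q$ in the biquadratic field $KK'$. By (14) and Lemma 7, its four conjugates have absolute values at most
$$e^{-6T+o(T)},\qquad e^{0.2T+o(T)},\qquad e^{0.2T+o(T)},\qquad e^{4.4T+o(T)}.$$
The algebraic integer $(tt')^4\Theta$ thus has norm at most $e^{-1.2T+o(T)}$ in absolute value. So $\Theta=0$. Then $R/Q=R'/Q'\in K\cap K'=\mathbb Q$, a contradiction.

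*The nonlinear terms coincide.* Now $K=K'$. Let $i$ be least with $r_i\ne0$, and put $Y=X_i-X_i'$. By (14), (15) and Lemma 7(c),
$$|Y|\le H^{O(1)}\big(H^{-\Lambda/7}|X_i|+e^{-4T}\big),\qquad |\bar Y|\le H^{O(1)}/|X_i|.$$
Since $|X_i|\gg e^{-2.2T}$, the algebraic integer $(tt')^4Y$ has norm $o(1)$. Hence $Y=0$, contradicting Lemma 8. ∎

## 5. Large sets of ties

We prove Theorem 1 by contradiction, along a sequence $N\to\infty$. All objects depend on $N$, statements are meant for large $N$, and we pass to subsequences freely.

A set $E$ of ties (more precisely, a sequence of such sets) is **large** if it lies in one $T_0$-box and
$$\log|E|/\log\Lambda\to\infty.$$
There are only $\Lambda^{O(1)}$ boxes of level $T_0$. So if Theorem 1 is false, a large set exists.

The **depth** $d(E)$ is the greatest level at which $E$ lies in one box. It is less than $2N$. We call the factors of this box the $u$-cell and the $v$-cell of $E$.

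No box containing a large set has a point as a factor. Indeed, suppose $f(u)\le T$. Then $f(v)\le h(v)=h(u)\le T+1$. So each tie of the box is alone in its $T^+$-box, and there are only $O(\Lambda^4)$ such ties by Proposition 6.

**Lemma 9.** *Let $E$ be large and let $r\ge2$ be fixed. There are a level $T$ and large subsets $E_1,\dots,E_r\subset E$, lying in distinct $T$-boxes, with $T=o(d(E_i))$ for each $i$.*

We call this a **split** of $E$ at level $T$.

*Proof.* Let $B=O(\Lambda^4)$ be the bound of Proposition 6. Let $J=O(\Lambda)$ be the number of levels up to the first one that is at least $2N$. Call a box heavy if it contains at least $|E|/(rBJ)$ elements of $E$, and light otherwise.

The $T_0$-box of $E$ is heavy, and the boxes at the last level are light. So $E$ is covered by the light boxes that lie directly below heavy ones. If every level had fewer than $r$ heavy boxes, fewer than $rBJ$ light boxes would cover $E$, which is impossible. So some level $T$ has $r$ heavy boxes.

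From each of them descend $s$ further levels, always choosing the most populated box. This loses a factor at most $B^s$. Let $s\to\infty$ with $s=o(\log|E|/\log\Lambda)$. ∎

Call a large set $E$ **separating** if every large $F\subset E$ has the following two properties.

- The $v$-cell of $F$ is a cone.
- In every split of $F$ at a level $T$, the $v$-cones of any two parts have between them a primitive vector with $f\le2T$.

The next lemma says that the gradient cannot satisfy a linear relation on every large part of such a set.

**Lemma 10.** *Let $E$ be separating and let $C_0$ be a constant. Let $\mathcal C\subset\mathbb R$ be a set such that every tame integer combination of three elements of $\mathcal C$ which is $O^*(e^{-T_0})$ vanishes. Then it is impossible that every large $F\subset E$ admits $w_F\in\mathbb Z^2$ and $\xi_F\in\mathcal C$ with*
$$0<|w_F|\le N^{C_0},\qquad |\lambda_v(w_F)-\xi_F|\le e^{-d(F)}\quad\text{for all }(u,v)\in F.\tag{16}$$

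*Proof.* Suppose that every large $F\subset E$ does. Consider all pairs $(w,\xi)\in\mathbb Z^2\times\mathcal C$ such that $0<|w|\le N^{C_0}$ and $|\lambda_v(w)-\xi|\le e^{-T_0}$ for some $(u,v)\in E$.

By (9) and the hypothesis on $\mathcal C$, any tame linear relation among three of these vectors $w$ also holds among the corresponding numbers $\xi$. Choose a basis of their span from among them. By Cramer's rule, there is a linear form $\lambda^0$ with $\lambda^0(w)=\xi$ for all these pairs. In particular, $\xi_F=\lambda^0(w_F)$.

Split $E$ into $E_1,E_2$ at a level $T$, and choose $(u_i,v_i)\in E_i$. By (8), $\|\lambda_{v_1}-\lambda_{v_2}\|\ge e^{-4T}$. So we may assume that $\|\lambda_{v_1}-\lambda^0\|\ge\frac12e^{-4T}$. For every large $F\subset E_1$, (9) and (16) give
$$(\lambda_{v_1}-\lambda^0)(w_F)=O(e^{-d(E_1)}).$$
Since $T=o(d(E_1))$, Cramer's rule shows that $w_F$ is parallel to $w_{E_1}$. Let $w_0$ be a primitive integer vector on that line. Then, for every large $F\subset E_1$,
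$$|(\lambda_v-\lambda^0)(w_0)|\le e^{-d(F)}\quad\text{for all }(u,v)\in F.\tag{17}$$

Split $E_1$ in two. One part has a $v$-cone that contains neither $w_0$ nor $-w_0$. On this cone, $\gamma\wedge w_0$ is a nonzero integer of constant sign. Split that part into $F_1,F_2$ at a level $U$. For $v$ from $F_1$ and $\tilde v$ from $F_2$, formula (7) gives $|(\lambda_v-\lambda_{\tilde v})(w_0)|\ge e^{-4U}$. This contradicts (17), because $U=o(d(F_i))$. ∎

## 6. Proof of Theorem 1

We show that no large set exists.

### Step 1. No large set has all its $u$ on one ray, or all its $v$ on one ray

By symmetry, suppose that every tie of a large set $E$ has the form $(g\alpha,v)$, for a single $\alpha\in\mathcal P$.

At each level, a ray meets exactly one cell that is not a point. So the parts of any split of a large subset of $E$ have different $v$-cells at the level of the split. In particular, no large subset has all its $v$ on one ray, since it could not be split. Hence all the $v$-cells are cones, and $E$ is separating.

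Let $F\subset E$ be large, and take distinct ties $(g\alpha,v)$ and $(\tilde g\alpha,\tilde v)$ in $F$. Then $v\ne\tilde v$, since $m$ is strictly increasing along a ray. The $u$-cell of $F$ is not a point, so $gf(\alpha)$ and $\tilde gf(\alpha)$ exceed $d(F)$. By (2) and (9),
$$\lambda_v(v-\tilde v)=(g-\tilde g)f(\alpha)+O^*(e^{-2d(F)}).$$
By (9), the same estimate holds with the form $\lambda_v$ taken from any tie of $F$. This contradicts Lemma 10 with $\mathcal C=\mathbb Z f(\alpha)$.

Now suppose that a large set $E$ exists. By what we have just proved, at most $\Lambda^{O(1)}$ of its ties have a member on any one ray. After a greedy selection, we may assume that **the vectors $u$ in $E$ have distinct slopes, and so do the vectors $v$**. Every box containing a large subset of $E$ is then a product of two cones.

### Step 2. Reduction to a plane

For a large $F\subset E$ and a tie $(u,v)\in F$, consider the linear form $\Phi=(\lambda_u,-\lambda_v)$ on $\mathbb R^4$. It has norm $\asymp1$. By (9), it is $O^*(e^{-2d(F)})$ on every tie of $F$. By Cramer's rule, $E$ cannot span $\mathbb R^4$.

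Split $E$ into $E_1,E_2$ at a level $T$, and put $S=\min_i d(E_i)$. Choose $(u_i,v_i)\in E_i$, with forms $\Phi_i$. Suppose both parts span three-dimensional spaces. These spaces coincide, and each $\Phi_i$ has norm $O^*(e^{-2S})$ on that common space. Hence $\Phi_2=\tau\Phi_1+O^*(e^{-2S})$ for some real $\tau$.

The two parts lie in different $T$-boxes. By symmetry we may assume that $u_1<\gamma<u_2$ for some $\gamma\in\mathcal P_T$. By (7),
$$(\lambda_{u_2}-\lambda_{u_1})(u_1)\le-e^{-2T},\qquad(\lambda_{u_2}-\lambda_{u_1})(u_2)\ge e^{-2T}.$$
The left sides equal $(\tau-1)\lambda_{u_1}(u_i)+O^*(e^{-2S})$ for $i=1,2$. Moreover $\lambda_{u_1}(u_i)=f(u_i)+o(1)>0$ by (9). So $\tau<1$ and $\tau>1$, which is absurd.

Replacing $E$ by one of the two parts, we may assume that it spans a plane. The slopes are distinct on both sides, so
$$v=Mu\qquad\text{for all }(u,v)\in E,$$
where $M\in GL_2(\mathbb Q)$ and both $M$ and $M^{-1}$ have tame entries. Evaluating $\Phi$ on two ties of a large set $F\subset E$ gives
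$$\|\lambda_u-\lambda_v\circ M\|=O^*(e^{-2d(F)})\qquad\text{for all }(u,v)\in F.\tag{18}$$

Take ties $(u_1,v_1)$ and $(u_2,v_2)$ from two parts of any split, at a level $T$, of a large subset of $E$. By (8), one of $\|\lambda_{u_1}-\lambda_{u_2}\|$ and $\|\lambda_{v_1}-\lambda_{v_2}\|$ is at least $e^{-2T}$. By (18), both are at least $e^{-3T}$. So by (4), the sum (7) contains a term with $f(\gamma)\le2T$ on each side. This $\gamma$ lies in neither part's cone, since their depths exceed $2T$. We have shown:

**(S)** On both the $u$-side and the $v$-side, the cones of any two parts of a split at level $T$ have between them a primitive vector with $f\le2T$.

In particular, $E$ is separating. Since $M$ is linear, in a split into three parts the same part is in the middle on both sides.

### Step 3. $M$ is not in $GL_2(\mathbb Z)$

Suppose it is, and split $E$ into three parts. The ends of the middle $u$-cone are nonnegative combinations of vectors $u$ from the two outer parts. So $M$ maps them into $\mathcal S$, and hence to a Farey pair.

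Each tie in the middle part has the form $(g\alpha,gM\alpha)$ with $\alpha,M\alpha\in\mathcal P$. By (2), $t_\alpha=t_{M\alpha}$. There are at least two different such $\alpha$, so Lemma 4 shows that $M$ is the identity. This contradicts $u\ne v$.

### Step 4. Every large subset satisfies a linear relation

Let $F\subset E$ be large, and put $S=d(F)$. We split three times.

1. Split $F$ into three parts and keep the middle one, $F'$. On each side, the ends of the cone of $F'$ lie inside the cone of $F$, so they have $f>S$.
2. Split $F'$ in two and keep either part, $F''$. By (S), its cones are proper subcones of those of $F'$. So they avoid the mediants of the cones of $F'$.
3. Split $F''$ into three parts, at a level $T>S$. Choose ties $(u_1,v_1)$ and $(u_3,v_3)$ from the outer parts.

Let $I$ be the set of primitive vectors that occur in (7) for $u_1,u_3$. Let $I'$ be the corresponding set for $v_1,v_3$. Lemma 5 applies to both sets, and gives Farey pairs $\alpha,\beta\in I$ and $\alpha',\beta'\in I'$. By (S), each set contains two vectors with $f\le2T$. So $\alpha,\beta,\alpha',\beta'$ all have $f\le2T$, and in particular they are tame.

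Subtract the two instances of (18) for the outer parts, and use (7). For every tame $w$ we get
$$\sum_{\gamma\in I}c_\gamma\,\gamma\wedge w=\pm\sum_{\gamma\in I'}c_\gamma\,\gamma\wedge Mw+O(e^{-7T}).\tag{19}$$

*Case 1: $M\alpha\ne\alpha'$.* Choose $w\in\{(1,0),(0,1),(1,1)\}$ with $\alpha\wedge w\ne0$ and $\alpha'\wedge Mw\ne0$. By Lemma 5 and (4), the terms at $\alpha$ and $\alpha'$ dominate the two sides of (19), with relative error $O^*(e^{-2S})$. Taking logarithms of absolute values gives
$$2f(\alpha')-2f(\alpha)=\log\rho+O^*(e^{-2S}),\qquad \rho=\frac{|\alpha'\wedge Mw|}{|\alpha\wedge w|}.$$
The rational number $\rho$ is tame. By (9) and (18), for every $(u,v)\in F$,
$$\lambda_v\big(2(\alpha'-M\alpha)\big)=\log\rho+O^*(e^{-2S}).$$

*Case 2: $M\alpha=\alpha'$.* Take $w=\alpha$ in (19). The terms at $\alpha$ and $\alpha'$ vanish. The dominant terms are now $\pm c_\beta$ and $\pm c_{\beta'}$, again with relative error $O^*(e^{-2S})$. As before, for every $(u,v)\in F$,
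$$\lambda_v(\beta'-M\beta)=O^*(e^{-2S}).$$
Here $\beta'\ne M\beta$. Otherwise $M$ would map one basis of $\mathbb Z^2$ to another, contrary to Step 3.

Let $n_0$ be a tame common denominator of the entries of $M$. In either case, multiplying the relation by $n_0$ gives (16), with an absolute constant $C_0$ and with
$$\mathcal C=\{n_0\log\rho:\ \rho\in\mathbb Q_{>0}\text{ of height at most }N^{C_0}\}.$$
By (B), this set satisfies the hypothesis of Lemma 10. Since $E$ is separating and $F$ was arbitrary, this contradicts Lemma 10.

Hence no large set exists, and Theorem 1 is proved. ∎

## References

- [Ai] M. Aigner, *Markov's Theorem and 100 Years of the Uniqueness Conjecture*, Springer, 2013.
- [BW] A. Baker and G. Wüstholz, Logarithmic forms and group varieties, *J. Reine Angew. Math.* 442 (1993), 19–62.
- [BH] E. Banaian and M. Huang, Orderings of generalized $k$-Markov numbers, arXiv:2604.17445.
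- [DLN] N. M. Doan, X. Li and V. Nguyen, Stable-norm boundary geometry on once-punctured tori, arXiv:2605.14574.
- [Ga] J. Gaster, Boundary slopes for the Markov ordering on relatively prime pairs, arXiv:2107.13499.
- [Hi] R. Hines, An infinite product on the Teichmüller space of the once-punctured torus, arXiv:2001.05557.
- [Hu] M. Huang, On the monotonicity of the generalized Markov numbers, arXiv:2204.11443.
- [LPTV] C. Lagisquet, E. Pelantová, S. Tavenas and L. Vuillon, On the Markov numbers: fixed numerator, denominator, and sum conjectures, arXiv:2010.10335.
- [LLRS] K. Lee, L. Li, M. Rabideau and R. Schiffler, On the ordering of the Markov numbers, arXiv:2010.13010.
- [MR] G. McShane and I. Rivin, A norm on homology of surfaces and counting simple geodesics, arXiv:math/0005222.
- [OS] C. O'Sullivan, Patterns in the Markov numbers and their generalizations, arXiv:2609.14149.
- [TZ] H. Tan and Y. Zhang, A computational verification of the Markov uniqueness conjecture for $z\le10^{500000}$, arXiv:2611.01007.
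- [Za] D. Zagier, On the number of Markoff numbers below a given bound, *Math. Comp.* 39 (1982), 709–723.
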